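\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\art}{\mathrm{art}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\N}{\mathrm N}
\newcommand{\Sha}{\mathrm{Sha}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\numberwithin{equation}{section}

\begin{document}

\title{Sylvester's problem in genus two and three}
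\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be $5$ or $7$ and let $p$ be a prime which is a primitive root modulo $\ell^2$. For an explicit power $\delta$ of $p$ we prove that the Jacobian of $y^2=x^\ell+\delta^2/4$ has analytic rank one, Mordell--Weil rank one, and finite Tate--Shafarevich group over $\Q$. For these primes we also prove the rank part of the Birch and Swinnerton-Dyer conjecture for all of the curves $x^5+y^5=p^k$ and $y^7=x(p^k-x)^2$ with $\ell\nmid k$. The points are Heegner points on a Fermat curve, viewed as a Shimura curve, and they are detected by a congruence cover.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be an odd prime, let $\delta$ be a nonzero rational number, and denote by $J^\delta$ the Jacobian of
$$
y^2=x^\ell+\delta^2/4 .
$$
This is an absolutely simple abelian variety over $\Q$ of dimension $(\ell-1)/2$, and is an isogeny factor of the Jacobian of $x^\ell+y^\ell=\delta$. Its $L$-function is a Hecke $L$-function of $\Q(\mu_\ell)$. When $\ell=3$ and $\delta$ is prime, finding the rank of $J^\delta(\Q)$ is Sylvester's problem on sums of two cubes. For larger $\ell$ the descent and the root numbers were studied by Stoll \cite{stoll1,stoll2}. As in the cubic case there are congruence classes of primes for which the Birch and Swinnerton-Dyer conjecture predicts rank one, and the problem is to produce the point.

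We assume
\begin{enumerate}
\item $\ell=5$ or $\ell=7$,
\item $p$ is a prime which generates $(\Z/\ell^2\Z)^\times$,
\item $\delta=p^k$ for an integer $k$ prime to $\ell$.
\end{enumerate}
Define $e(\delta)\in\F_\ell^\times$ by
$$
\delta^{\ell-1}\equiv 1+e(\delta)\ell \pmod{\ell^2}.
$$
For fixed $p$ the map $k\mapsto e(p^k)=k\,e(p)$ is a permutation of $\F_\ell^\times$. We say that an abelian variety $A$ over $\Q$ \emph{satisfies $\mathrm{BSD}(r)$} if
$$
\ord_{s=1}L(s,A)=\mathrm{rank}\,A(\Q)=r
$$
and $\Sha(A/\Q)$ is finite.

\begin{BigThm}\label{thmA}
If $e(\delta)=1$ then $J^\delta$ satisfies $\mathrm{BSD}(1)$. If $e(\delta)=-1$, or if $\ell=5$ and $e(\delta)=\pm2$, then $J^\delta$ satisfies $\mathrm{BSD}(0)$.
\end{BigThm}

For example the Jacobian of $y^2=x^5+p^2/4$ has rank one for every prime $p\equiv\pm3\pmod{25}$, and the Jacobian of $y^2=x^7+p^2/4$ has rank one for every prime $p\equiv10,33\pmod{49}$. For twists of the Fermat quintic and of the Klein quartic we can treat every value of $e(\delta)$.

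\begin{BigThm}\label{thmB}
If $\ell=5$ then the Jacobian of $x^5+y^5=\delta$ satisfies $\mathrm{BSD}(r)$ with
$$
r=\begin{cases}
1&\text{if }\delta^4\equiv 6\pmod{25}\\
2&\text{if }\delta^4\equiv 16\pmod{25}\\
0&\text{if }\delta^4\equiv 11,21\pmod{25}.
\end{cases}
$$
If $\ell=7$ then the Jacobian of $y^7=x(\delta-x)^2$ satisfies $\mathrm{BSD}(0)$ when $e(\delta)$ is a square in $\F_7$, and $\mathrm{BSD}(1)$ when it is not.
\end{BigThm}

\begin{Rem}
The primes allowed by (b) have density $2/5$ when $\ell=5$ and $2/7$ when $\ell=7$. The argument does not reach the remaining primes. In particular it misses the inert primes with $p^{\ell-1}\equiv1\pmod{\ell^2}$, which correspond to the class $8$ modulo $9$ in Sylvester's problem. Hypothesis (a) reflects the fact that $5$ and $7$ are the only primes for which the hyperbolic triangle group $(\ell,\ell,\ell)$ is arithmetic \cite{takeuchi}.
\end{Rem}

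For $\ell=3$ points of infinite order were constructed from CM points on modular curves by Satg\'e \cite{satge}, Elkies, and Dasgupta--Voight \cite{DV}. Sylvester's conjecture has now been proved along these lines by Yin and Burungale--Tian; see \cite{BT} and the references there. It also follows from the converse theorems in the preprints \cite{kriz,FW,openai}. Those theorems concern elliptic curves over $\Q$ or Hecke characters of imaginary quadratic fields, and do not apply to $J^\delta$ when $\ell\ge5$. For such $\ell$, Gross--Rohrlich \cite{GR} studied the case $\delta=1$, and Diaconu--Tian \cite{DT} proved the nonvanishing of infinitely many central values when $\delta$ varies in a totally real field containing $\Q(\mu_\ell)^+$. For $\ell=5$ Stoll--Yang \cite{SY} expressed the central value through theta series, and Jeong--Park--Yhee \cite{JPY} gave a criterion for its nonvanishing. We know of no earlier infinite family of absolutely simple abelian varieties over $\Q$, of dimension greater than one, whose $L$-functions are proved to have a simple zero at $s=1$.

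The main step is Theorem \ref{main}, which treats all but one of the cyclic quotients of a twisted Fermat curve at once. We identify the Fermat curve of degree $\ell$ with a component of a Shimura curve over $F=\Q(\mu_\ell)^+$. Its points at infinity become CM points for $K=\Q(\mu_\ell)$, and the CM points of conductor $p$ descend to $x^\ell+y^\ell=\delta$ when $e(\delta)=-2$. Since $p$ is inert in $K$, CM points of these two kinds lie on the same component when their orientations are \emph{opposite}. The inertia group at $\ell$ therefore acts in opposite directions on their fibers in a congruence cover. This shows that the Heegner divisor is not divisible by $\ell$. On the other hand the divisor reduces to zero at $p$, and the two facts together give it infinite order.

The use of unramified abelian covers to detect Heegner divisors goes back to the Eisenstein descent of Mazur \cite{mazur} and Gross \cite{gross}; see also Vatsal \cite{vatsal}. Descending a CM point to a twist by means of a modular automorphism is the method of \cite{satge,DV}. We pass to $L$-functions by the formulas of Waldspurger \cite{waldspurger} and Yuan--Zhang--Zhang \cite{YZZ}.

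\subsection{Notation and conventions}

Hypotheses (a), (b), and (c) remain in force throughout.

Set $\zeta=e^{2\pi i/\ell}$, $K=\Q(\zeta)\subset\C$, $F=K\cap\R$, and $d=[F:\Q]$. Let $\eta$ be the quadratic idele class character of $K/F$. The element $\lambda=\zeta-\zeta^{-1}$ generates the prime of $K$ above $\ell$ and satisfies $\overline\lambda=-\lambda$. Its square generates the prime $\fp$ of $F$ above $\ell$, which is the discriminant of $K/F$. The field $K$ has class number one, $F$ has narrow class number one, and $\co_K^\times=\mu_\ell\cdot\co_F^\times$. In particular $F$ has units of every signature, and its totally positive units are squares. We have $\zeta_F(-1)=1/30$ if $\ell=5$ and $\zeta_F(-1)=-1/21$ if $\ell=7$.

The prime $p$ is inert in $K$. Put $q=p^d$. By (b),
$$
q+1=\ell h\qquad\text{with }\ell\nmid h.
$$

A hat denotes finite adeles, or profinite completion in the case of an order. If $x$ is an invertible element of an $F$-algebra, $x_\fp$ is the finite idele with component $x$ at $\fp$ and component $1$ elsewhere, and $x_p$ is defined in the same way. The Artin map $\art:\widehat K^\times\to\Gal(K^{\mathrm{ab}}/K)$ takes uniformizers to geometric Frobenius elements. All $L$-functions are normalized to have center $s=1$.

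\section{Fermat quotients and their $L$-functions}

\subsection{Hecke characters}\label{hecke}

Suppose $a,b\in\Z$ with $\ell\nmid ab(a+b)$. Let $C^\delta_{a,b}$ be the smooth projective curve with affine equation
$$
v^\ell=\delta^{a+b}u^a(1-u)^b,
$$
and let $J^\delta_{a,b}$ be its Jacobian, of dimension $d$. We omit the superscript when $\delta$ is replaced by $1$. Thus $J^\delta=J^\delta_{1,1}$, and the Jacobian of $x^\ell+y^\ell=\delta$ is isogenous over $\Q$ to $\prod_{b=1}^{\ell-2}J^\delta_{1,b}$.

The curve $C^\delta_{a,b}$ is determined over $\Q$ by the triple $(a,b,-a-b)$ modulo $\ell$ and the constant $\delta^{a+b}$ modulo $\ell$-th powers. Permuting $0,1,\infty$ permutes the triple and leaves the constant unchanged. Replacing $v$ by $v^m$, with $\ell\nmid m$, multiplies the triple by $m$ and raises the constant to the power $m$. It follows that
\begin{align}
C^\delta_{1,1}&\cong C^{\delta^{-2}}_{1,-2},\label{iso1}\\
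C^\delta_{1,2}&\cong C^\delta_{1,3}\cong C^{\delta^2}_{1,1}\quad\text{if }\ell=5,\label{iso2}\\
C^\delta_{1,2}&\cong C^{\delta^2}_{1,2}\quad\text{if }\ell=7.\label{iso3}
\end{align}

The automorphisms $[\omega](u,v)=(u,\omega v)$ with $\omega\in\mu_\ell$ define an action of $\co_K$ on $J^\delta_{a,b}$ over $K$, compatible with the action of $\Gal(K/\Q)$. Let $\varphi$ be the $K$-valued Hecke character of $J_{a,b}$. It is a Jacobi sum character of conductor dividing $\lambda^2$; see \cite{weil,hasse}. For each embedding $\iota:K\to\C$ let $\pi^\iota$ be the automorphic induction of $\iota\varphi$ to $F$. The $\pi^\iota$ are the cuspidal representations attached to the abelian variety $J_{a,b}\times_\Q F$ with its real multiplication by $\co_F$. They have parallel weight $2$ and trivial central character.

Define $\nu_\delta:\Gal(\overline K/K)\to\mu_\ell$ by $\nu_\delta(\sigma)=\sigma(\delta^{1/\ell})/\delta^{1/\ell}$, and view it also as an idele class character. The extension $K(\delta^{1/\ell})/F$ is dihedral, so $\nu_\delta(\overline t)=\nu_\delta(t)^{-1}$. As $\nu_\delta$ has odd order, it is trivial on $\widehat F^\times$. The Hecke characters of $J^\delta_{a,b}$ and $J^{1/\delta}_{a,b}$ are the two characters $\varphi\nu_\delta^{\pm(a+b)}$. The group $\Gal(K/\Q)$ permutes the $\co_K$-eigenlines in a Tate module simply transitively, so each Tate module is induced from any one of its eigenlines. Hence for every $\iota$ the Rankin--Selberg $L$-function factors as
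\begin{equation}\label{factor}
L(s,\pi^\iota,\iota\nu_\delta^{a+b})=L(s,J^\delta_{a,b})\cdot L(s,J^{1/\delta}_{a,b}),
\end{equation}
where the $L$-functions on the right are taken over $\Q$.

\subsection{A ring class field}

Set
$$
W=\widehat\co_F^\times\cdot\{t\in\widehat\co_K^\times\mid t\equiv1\bmod\lambda^2p\}
$$
and let $H/K$ be the abelian extension with Galois group $G=\widehat K^\times/K^\times W$. Define $\sigma_1=\art(\zeta_\fp)\in G$. The group $(\co_K/\lambda^2)^\times/\F_\ell^\times$ has order $\ell$ and is generated by $\zeta$. As $K$ has class number one,
\begin{equation}\label{class one}
\widehat K^\times=K^\times\cdot\widehat\co_F^\times\cdot\{t\in\widehat\co_K^\times\mid t\equiv1\bmod\lambda^2\}.
\end{equation}

\begin{Lem}\label{ring class}
The extension $H/K$ is totally ramified at $p$, and $G=\langle\sigma_1\rangle\times G'$ with factors of orders $\ell$ and $h$. Moreover $\delta^{1/\ell}\in H$ and
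$$
\nu_\delta(\sigma_1)=\zeta^{-e(\delta)}.
$$
\end{Lem}

\begin{proof}
We have $\widehat\co_K^\times/W=\mu_\ell\times\F_{q^2}^\times/\F_q^\times$, and $G$ is the quotient of this group by the diagonal image of $\mu_\ell$. Thus the second factor maps isomorphically onto $G$, and $\sigma_1=\art(\zeta_p)^{-1}$ has order $\ell$. This proves the first two claims.

The character $\nu_\delta$ is trivial on $\widehat F^\times$, unramified outside $\lambda p$, and tame at $p$. The $\ell$-th power Hilbert symbol of $K_\lambda$ is trivial on pairs of units congruent to $1$ modulo $\lambda^i$ and $\lambda^{i'}$ whenever $i+i'>\ell$. Since $\delta^{\ell-1}\equiv1\bmod\lambda^{\ell-1}$, the conductor of $\nu_\delta$ at $\lambda$ divides $\lambda^2$. So $\nu_\delta$ is trivial on $W$. Finally the formula for the tame symbol at $p$ gives
$$
\nu_\delta(\art(\zeta_p))=\zeta^{k(q^2-1)/\ell}=\zeta^{e(\delta)},
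$$
as $q^2=p^{\ell-1}$.
\end{proof}

\subsection{Ranks}

We will use the theorem of Gross--Zagier and Kolyvagin over totally real fields in the following form. Let $A/F$ be an abelian variety with real multiplication, attached to a cuspidal representation $\pi$ of parallel weight $2$ and trivial central character, and suppose that $\pi$ is square integrable at some finite place. If $r=\ord_{s=1}L(s,\pi)\le1$ then $A(F)$ has rank $r\dim A$ and $\Sha(A/F)$ is finite. This is due to Kolyvagin--Logachev \cite{KL} and Zhang \cite{zhang} under conditions on the level. The conditions are removed by \cite[Theorem 1.2]{YZZ} and \cite[Theorem 3.2]{nekovar}, applied to an auxiliary CM extension of $F$ provided by \cite[Theorem B]{FH}. There are infinitely many such extensions, and one chooses it so that $A$ does not acquire complex multiplication over it.

\begin{Prop}\label{kolyvagin}
If $r=\ord_{s=1}L(s,J^\delta_{a,b})\le1$ then $J^\delta_{a,b}$ satisfies $\mathrm{BSD}(r)$, and $J^\delta_{a,b}(K)\otimes\Q$ has dimension $r$ over $K$.
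\end{Prop}

\begin{proof}
Each representation $\pi$ attached to $A=J^\delta_{a,b}\times_\Q F$ has $L(s,\pi)=L(s,J^\delta_{a,b})$. On the units at $p$ the inducing character has order $\ell$ and is inverted by complex conjugation, so $\pi_p$ is supercuspidal. Therefore $A(F)\otimes\Q$ has dimension $r$ over $F$ and $\Sha(A/F)$ is finite. The group $\Gal(K/\Q)$ acts semilinearly on the $K$-vector space $J^\delta_{a,b}(K)\otimes\Q$, and Galois descent gives the claims about ranks. The kernel of $\Sha(J^\delta_{a,b}/\Q)\to\Sha(A/F)$ lies in the finite group $H^1(F/\Q,A(F))$.
\end{proof}

\section{Quaternion algebras}\label{quaternions}

Fix a unit $\beta\in\co_F^\times$, to be specified in \S\ref{values} and again in \S\ref{derivatives}. Let $B=K\oplus Kj$ be the quaternion algebra over $F$ in which $j^2=\beta$ and $jt=\overline tj$ for $t\in K$. Denote its reduced norm by $\N$.

\subsection{Preliminaries}

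The order $R=\co_K\oplus\co_Kj$ has reduced discriminant $\fp$. Hence at every finite place other than $\fp$ the algebra $B$ is split and $R$ is maximal. At $\fp$ the order is maximal if $B$ is ramified, and is an Eichler order of level $\fp$ if $B$ is split. The ideal $\lambda R$ is two-sided, with quotient
$$
\fk=R/\lambda R=\F_\ell[j].
$$
Write $x\mapsto\overline x$ for the automorphism $j\mapsto-j$ of $\fk$. Define $U_0=\widehat R^\times$ and, for $n\ge1$,
$$
U_n=\widehat\co_F^\times\cdot\{x\in\widehat R^\times\mid x\equiv1\bmod\lambda^n\}.
$$
These groups are normalized by $U_0$ and by $\lambda_\fp$.

Fix $g\in R_p$ whose reduced norm is a uniformizer, and regard $g$ as an element of $\widehat B^\times$ with trivial components away from $p$. As $pg^{-1}\in R_p$,
\begin{equation}\label{W}
g^{-1}Wg\subset U_2 .
\end{equation}
The character $\epsilon=\eta\circ\N$ of $\widehat B^\times$ is trivial on $U_1$ and on $\widehat K^\times$. Because $p$ is inert in $K$,
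\begin{equation}\label{sign g}
\epsilon(g)=-1 .
\end{equation}

\subsection{Local calculations at $\fp$}

The map $1+x\mapsto x$ identifies $U_n/U_{n+1}$ with $\lambda^n\fk$ for $n$ odd, and with $\lambda^n\fk/\lambda^n\F_\ell$ for $n\ge2$ even. We have $[U_m,U_n]\subset U_{m+n}$, and on these quotients the commutator is given by $[x,y]=xy-yx$. Abbreviate
$$
\Delta=U_1/U_2=\lambda\fk .
$$
The class of $\zeta_\fp$ spans the line $\F_\ell\lambda\subset\Delta$. For $x\in\fk$ and $w\in U_0$, conjugation on $\Delta$ is given by
\begin{equation}\label{conjugation}
w^{-1}(\lambda x)w=\lambda x\cdot w/\overline w
\hspace{1cm}
\lambda_\fp^{-1}(\lambda x)\lambda_\fp=\lambda\overline x ,
\end{equation}
where on the right $w$ denotes its image in $\fk^\times$.

\begin{Lem}\label{key}
Let $D\subset\Delta$ be a line other than $\F_\ell\lambda j$, and let $V$ be its preimage in $U_1$. Then $t_0=(1+\lambda^3)_\fp$ has nontrivial image in the abelianization of $V/U_4$.
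\end{Lem}

\begin{proof}
Choose $w\in V$ whose image $\lambda(c_0+c_1j)$ spans $D$. By hypothesis $c_0\ne0$. The group $V/U_4$ is generated by $w$ and the abelian normal subgroup $U_2/U_4$, and $U_3/U_4$ is central. Its commutator subgroup is therefore the line in $U_3/U_4=\lambda^3\fk$ spanned by
$$
[\lambda(c_0+c_1j),\lambda^2j]=2\lambda^3(\beta c_1+c_0j).
$$
This line does not contain $\lambda^3$, which is the class of $t_0$.
\end{proof}

\section{Central values}\label{values}

In this section $\ell=5$, $(a,b)=(1,1)$, and $\beta=-1$. The algebra $B$ is totally definite, and hence is split at $\fp$.

\subsection{A form with complex multiplication}

By Eichler's formula \cite[Chapter 26]{voight} the mass of $R$ is
$$
2^{1-d}\,|\zeta_F(-1)|\cdot(\ell+1)=1/10 .
$$
The elements $\zeta$ and $j$ generate a subgroup of order $10$ in $R^\times/\co_F^\times$. This is the whole group: any unit of $R$ can be scaled to have reduced norm $1$, and if $x\overline x+y\overline y=1$ with $x,y\in\co_K$ then one of $x,y$ is zero and the other is a root of unity. So $R$ has class number one and $\widehat B^\times=B^\times U_0$.

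The group $U_0/U_1=\fk^\times/\F_5^\times$ is cyclic of order $4$, and $R^\times$ maps onto its subgroup of order $2$. The element $w_0=(1+j)_\fp$ has reduced norm $2$ at $\fp$, so $\epsilon(w_0)=-1$. We conclude that
\begin{equation}\label{cosets}
\widehat B^\times=B^\times U_1\sqcup B^\times w_0U_1,\qquad
B^\times U_1=\ker(\epsilon),\qquad
B^\times\cap U_1=\mu_5\co_F^\times .
\end{equation}

Let $\psi:\Delta\to\mu_5$ be a character with kernel $\F_5\lambda$. Since $(1+j)/(1-j)=j$, (\ref{conjugation}) shows that
\begin{equation}\label{psi}
\psi(w_0^{-1}\zeta_\fp w_0)\ne1 .
\end{equation}
Define a function $f$ on $B^\times\backslash\widehat B^\times/\widehat F^\times$ by setting $f(\gamma w)=\psi(w)$ for $\gamma\in B^\times$ and $w\in U_1$, and $f=0$ outside $\ker(\epsilon)$.

\begin{Lem}\label{CM form}
The function $f$ generates an irreducible automorphic representation whose Jacquet--Langlands lift is one of the $\pi^\iota$.
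\end{Lem}

\begin{proof}
A left $B^\times$-invariant function which transforms by $\psi$ under $U_1$ takes the same value at $w_0$ and $\zeta w_0$, and so vanishes at $w_0$ by (\ref{psi}). Such functions are therefore multiples of $f$, and it follows that $f$ lies in a single irreducible representation. This representation is not one-dimensional, as characters of $\widehat B^\times/\widehat F^\times$ are quadratic. Let $\pi$ be its lift. It is cuspidal of parallel weight $2$, has trivial central character, and is unramified outside $\fp$.

The equality $\epsilon f=f$ implies $\pi\otimes\eta\cong\pi$. Thus $\pi$ is induced from a Hecke character $\varphi'$ of $K$ whose infinity type is a CM type. The image of $U_1$ in $\mathrm{PGL}_2(F_\fp)$ is a pro-$5$ Iwahori subgroup, and the two simple affine root lines in $\Delta$ correspond to the nontrivial idempotents of $\fk\cong\F_5\times\F_5$. The character $\psi$ is nontrivial on both. Hence $\pi_\fp$ is a simple supercuspidal representation, and has conductor $\fp^3$ \cite{knightly-li}. So $\varphi'$ has conductor $\lambda^2$.

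The four CM types of $K$ are Galois conjugate, and we may choose $\iota$ so that $\iota\varphi$ and $\varphi'$ have the same infinity type. Their quotient is a finite order character, trivial on $\widehat F^\times$ and of conductor dividing $\lambda^2$. It is trivial by (\ref{class one}).
\end{proof}

\subsection{A toric period}

\begin{Prop}\label{rank zero}
There is an integer $m$ prime to $5$ such that
$$
L(1,J^{p^m})\cdot L(1,J^{p^{-m}})\ne0 .
$$
\end{Prop}

\begin{proof}
By (\ref{W}) the function $t\mapsto f(tgw_0)$ on $\widehat K^\times$ factors through $G$. By (\ref{sign g}) and (\ref{cosets}) all of its values are fifth roots of unity. Translation by $\zeta_\fp$ multiplies it by the nontrivial root of unity (\ref{psi}). Let $\chi$ be the character of $G$ of order $5$ whose value at $\sigma_1$ is the inverse of this root of unity. Then
$$
\sum_{t\in G}\chi(t)f(tgw_0)=5\sum_{t\in G'}f(tgw_0).
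$$
The last sum is congruent to $h$ modulo $\lambda$, and so is not zero. Waldspurger's formula \cite{waldspurger}, in the form \cite[Theorem 1.4]{YZZ}, expresses the square of the absolute value of this period as a multiple of $L(1,\pi^\iota,\chi)$, with $\iota$ as in Lemma \ref{CM form}. Hence $L(1,\pi^\iota,\chi)\ne0$. By Lemma \ref{ring class} we have $\chi=\iota\nu_{p^m}^2$ for some $m$ prime to $5$, and the claim follows from (\ref{factor}).
\end{proof}

\section{Central derivatives}\label{derivatives}

Now let $\ell$ be $5$ or $7$, and choose $\beta$ to be positive under $F\subset\R$ and negative under the other real embeddings. Then $B$ is split at exactly one archimedean place. It is ramified at $\fp$ if $\ell=5$ and split at $\fp$ if $\ell=7$. Accordingly $\fk$ is $\F_{25}$ or $\F_7\times\F_7$. In both cases the elements of norm one in $\fk$ form a cyclic group of order $6$.

\subsection{Shimura curves}

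Fix $B\otimes_F\R\cong M_2(\R)$, so that $B^\times$ acts on $\C-\R$. The subgroup $K^\times$ has two fixed points $z_0$ and $\overline z_0$, labeled so that $t\in K^\times$ acts on the tangent space at $z_0$ by $t/\overline t$. We may assume that $\mathrm{Im}(z_0)>0$. For $n\ge1$ let $X_n$ be the canonical model over $F$ of
$$
X_n(\C)=B^\times\backslash(\C-\R)\times\widehat B^\times/U_n .
$$
The normalizer of $U_n$ acts on $X_n$ on the right, by automorphisms defined over $F$. For $t\in\widehat K^\times$ the reciprocity law \cite[Definition 12.8]{milne} reads
\begin{equation}\label{reciprocity}
\art(t)[z_0,x]=[z_0,tx]
\hspace{1cm}
\art(t)[\overline z_0,x]=[\overline z_0,\overline tx].
\end{equation}
The second formula follows from the first, as $jz_0=\overline z_0$.

The curve $X_n$ has two geometric components, interchanged by $\Gal(K/F)$. They are the fibers of
$$
[z,x]\mapsto\mathrm{sign}(\mathrm{Im}\,z)\cdot\epsilon(x).
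$$
Let $X_n^\circ$ be the fiber above $-1$, a geometrically connected curve over $K$. By (\ref{sign g}) it contains both of the points
$$
P_0=[\overline z_0,1]
\hspace{1cm}
P=[z_0,g].
$$
From (\ref{reciprocity}), (\ref{class one}), and (\ref{W}) we see that $P_0\in X_2^\circ(K)$ and $P\in X_2^\circ(H)$.

\begin{Lem}\label{triangle}
The cover $X_n^\circ\to X_1^\circ$ is Galois with group $U_1/U_n$. The curve $X_1^\circ$ has genus zero, $X_2^\circ\to X_1^\circ$ has exactly three branch points, and $X_n^\circ\to X_2^\circ$ is unramified for $n\ge2$.
\end{Lem}

\begin{proof}
Let $R^1$ be the group of elements of $R$ of reduced norm one, and let $\Gamma_n$ be the subgroup of elements congruent to $1$ modulo $\lambda^n$. Because totally positive units are squares, $X_n^\circ(\C)$ is the quotient of the lower half plane by $\Gamma_n$. Strong approximation gives $\Gamma_1/\Gamma_n\cong U_1/U_n$, and shows that $\Gamma_1$ has index $3$ in $R^1/\{\pm1\}$.

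The group $\Gamma_1$ embeds in a pro-$\ell$ group, and its elements have degree at most $2$ over $F$. A nontrivial element $\gamma\in\Gamma_1$ of finite order therefore has order $\ell$. Then $\N(\gamma-1)$ generates $\fp$, so $\gamma\notin\Gamma_2$. Thus $\Gamma_2$ is torsion free. This proves the last claim, and shows that the branch points are the elliptic points of $\Gamma_1$.

By the area formula \cite[Chapter 39]{voight}, the covolume of $R^1/\{\pm1\}$ divided by $2\pi$ is $2^{2-d}|\zeta_F(-1)|(\ell\mp1)$, with the upper sign for $\ell=5$. This is $2/15$ for $\ell=5$ and $4/21$ for $\ell=7$. If $X_1^\circ$ has genus $g_1$ and $m$ elliptic points, we obtain
$$
2g_1-2+m(1-1/\ell)=1-3/\ell .
$$
Hence $m\equiv3\pmod\ell$, and $g_1\ge0$ forces $m=3$ and $g_1=0$.
\end{proof}

\subsection{The Fermat curve}

\begin{Prop}\label{fermat}
There is an isomorphism over $K$ between $X_2^\circ$ and the projective curve with affine equation $\xi_0^\ell+\xi_1^\ell=1$ under which
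\begin{enumerate}
\item $P_0$ is a point at infinity, and $\Delta$ is the group $\mu_\ell\times\mu_\ell$ which scales $\xi_0$ and $\xi_1$,
\item the class of $\zeta_\fp$ in $\Delta$ is $(\zeta^{-2},\zeta^{-2})$,
\item the line $\F_\ell\lambda j\subset\Delta$ is $\{(\omega,\omega^{-1})\mid\omega\in\mu_\ell\}$.
\end{enumerate}
\end{Prop}

\begin{proof}
On $X_2$ we have $[z,1]\cdot\zeta_\fp=[z,\zeta]=[\zeta^{-1}z,1]$. Thus $\zeta_\fp$ fixes $P_0$, and acts on the tangent space there by $\zeta^2$. In particular the inertia group at $P_0$ is $\F_\ell\lambda$.

Choose $w\in U_0$ of reduced norm one whose image in $\fk^\times$ has order $3$. It acts on $X_2^\circ$ over $K$, and its cube acts trivially on $X_1^\circ$. As $w/\overline w=w^2\notin\F_\ell$, (\ref{conjugation}) shows that $w$ does not preserve $\F_\ell\lambda$. So $w$ permutes the three branch points cyclically. Every ramification point of $X_2^\circ\to X_1^\circ$ is therefore the image of $P_0$ under an automorphism defined over $K$, and is $K$-rational.

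Let $u$ be a coordinate on $X_1^\circ$ over $K$ for which the branch points are $0,1,\infty$ and $u(P_0)=\infty$. By Kummer theory the function field of $X_2^\circ$ is obtained from $K(u)$ by adjoining $\ell$-th roots of $c_0u$ and $c_1(1-u)$, for some $c_0,c_1\in K^\times$. There are rational points above $u=1$ and $u=0$, so $c_0$ and $c_1$ are $\ell$-th powers. Taking $\xi_0^\ell=u$ and $\xi_1^\ell=1-u$ gives (a).

An element of $\Delta$ fixing $P_0$ has the form $(\omega,\omega)$, and it multiplies the local parameter $1/\xi_0$ by $\omega^{-1}$. This gives (b).

The automorphism $\lambda_\fp$ of $X_2^\circ$ fixes $P_0$, since $[\overline z_0,\lambda_\fp]=[\overline z_0,\lambda]=P_0$. By (\ref{conjugation}) it normalizes $\Delta$ but does not centralize it. It therefore induces a nontrivial automorphism of the $u$-line fixing $\infty$ and preserving $\{0,1\}$, namely $u\mapsto1-u$. Hence conjugation by $\lambda_\fp$ interchanges the two factors of $\mu_\ell\times\mu_\ell$. Both groups in (c) are equal to the $(-1)$-eigenspace of this conjugation.
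\end{proof}

\subsection{The Heegner divisor}

Fix $a,b$ as in \S\ref{hecke}, and define $\pr:X_2^\circ\to C_{a,b}$ by $(u,v)=(\xi_0^\ell,\xi_0^a\xi_1^b)$. This is the quotient by the line
$$
D=\{(\omega_0,\omega_1)\in\Delta\mid\omega_0^a\omega_1^b=1\}.
$$
As $\ell\nmid ab(a+b)$, the line $D$ meets each inertia group trivially and $\pr$ is unramified. It takes all points at infinity to the single point $\pr(P_0)$. With $G'$ as in Lemma \ref{ring class}, define
$$
Y=\sum_{\tau\in G'}\big(\pr(\tau P)-\pr(P_0)\big)\in J_{a,b}(H).
$$

By (\ref{reciprocity}) and Proposition \ref{fermat}(b), for every $\tau\in G$
\begin{equation}\label{eigen}
\sigma_1(\tau P)=(\tau P)\cdot\zeta_\fp=(\zeta^{-2},\zeta^{-2})\,\tau P .
\end{equation}
Thus $Y$ is fixed by $G'$ and $\sigma_1Y=[\zeta^{-2(a+b)}]Y$. If $e(\delta)=-2$ then Lemma \ref{ring class} lets us rewrite this as
\begin{equation}\label{twist}
\sigma Y=[\nu_\delta(\sigma)^{-(a+b)}]\,Y\qquad\text{for all }\sigma\in G .
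\end{equation}
Equivalently, the isomorphism $(u,v)\mapsto(u,\delta^{(a+b)/\ell}v)$ takes $Y$ to a point of $J^\delta_{a,b}(K)$.

\begin{Lem}\label{reduction}
If $Y$ has finite order then its order is a power of $p$.
\end{Lem}

\begin{proof}
Let $\mathfrak P$ be the prime of $H$ above $p$. The Fermat curve has good reduction at $\mathfrak P$, and $\sigma_1$ belongs to the inertia group. By (\ref{eigen}) the reduction of $\tau P$ is fixed by $(\zeta^{-2},\zeta^{-2})$. It is therefore equal to the reduction of a point at infinity $P_\tau$. The class of $\tau P-P_\tau$ lies in the kernel of reduction on the Fermat Jacobian. Its image $\pr(\tau P)-\pr(P_0)$ then lies in the kernel of reduction on $J_{a,b}$, which is a pro-$p$ group.
\end{proof}

\begin{Prop}\label{infinite order}
If $a\not\equiv b\pmod\ell$ then $Y$ has infinite order.
\end{Prop}

\begin{proof}
By Proposition \ref{fermat}(c) the hypothesis says that $D\ne\F_\ell\lambda j$. Let $V$ and $t_0$ be as in Lemma \ref{key}, and let $M$ be the abelianization of $V/U_4$, a finite $\ell$-group which we write multiplicatively. By Lemma \ref{triangle}, $X_4^\circ\to C_{a,b}$ is an unramified Galois cover over $K$ with group $V/U_4$. Let $C'\to C_{a,b}$ be the subcover with group $M$.

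A point $Q\in C_{a,b}(H)$ determines a homomorphism $\rho_Q:\Gal(\overline K/H)\to M$ by the rule $\sigma Q'=Q'\cdot\rho_Q(\sigma)$, where $Q'\in C'(\overline K)$ lies above $Q$. After twisting so that the fiber over $\pr(P_0)$ is split, $C'$ is the pullback of an isogeny onto $J_{a,b}$ with kernel $M$ \cite[Chapter VI]{serre}. The coboundary of this isogeny is a homomorphism
$$
\rho:J_{a,b}(H)\to\Hom(\Gal(\overline K/H),M)
$$
which takes $Q-\pr(P_0)$ to $\rho_Q\cdot\rho_{\pr(P_0)}^{-1}$.

Choose $\sigma_0\in\Gal(\overline K/K)$ lifting $\art(t_0)$. As $t_0\in W$, it acts trivially on $H$. Each $\tau P$ has the form $[z_0,tg]$ with $t\in\widehat K^\times$. The idele $t_0$ commutes with $t$ and $g$, and $t_0\overline t_0\in\widehat\co_F^\times$. On $X_4^\circ$ the reciprocity law (\ref{reciprocity}) therefore gives
$$
\sigma_0[z_0,tg]=[z_0,tg]\cdot t_0
\hspace{1cm}
\sigma_0[\overline z_0,1]=[\overline z_0,1]\cdot t_0^{-1}.
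$$
Each of the $h$ terms of $Y$ contributes $t_0^2$, and so
$$
\rho(Y)(\sigma_0)=t_0^{2h}\in M .
$$
This is nontrivial by Lemma \ref{key}, since $\ell\nmid 2h$. But $\rho$ kills every point of order prime to $\ell$, and the proposition follows from Lemma \ref{reduction}.
\end{proof}

\subsection{Simple zeros}

We need the following consequence of the Gross--Zagier formula of Yuan--Zhang--Zhang \cite[Theorem 1.2]{YZZ}, which allows arbitrary ramification. Suppose $\phi:\Jac(X_2)\to J_{a,b}$ is a homomorphism over $F$ and $\chi:G\to\C^\times$ is a nontrivial character. If
\begin{equation}\label{heegner}
\sum_{\sigma\in G}\chi(\sigma)\,\phi(\sigma P-P_0)\in J_{a,b}(H)\otimes\C
\end{equation}
has nonzero projection to the eigenspace on which $\co_F$ acts through $\iota$, then $L(s,\pi^\iota,\chi)$ has a simple zero at $s=1$.

Indeed the sum does not depend on the base point $P_0$, so its image in any simple quotient of $J_{a,b}\times_\Q F$ is a multiple of the Heegner point of \cite{YZZ}. The formula expresses the N\'eron--Tate height of the $\iota$-component as a multiple of $L'(1,\pi^\iota,\chi)$. The nonvanishing of the point also gives a nonzero toric functional, which forces the root number to be $-1$ by the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ}.

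\begin{Thm}\label{main}
Suppose that $e(\delta)=-2$ and $\ell\nmid ab(a+b)(a-b)$. Then $J^\delta_{a,b}$ satisfies $\mathrm{BSD}(1)$ and $J^{1/\delta}_{a,b}$ satisfies $\mathrm{BSD}(0)$.
\end{Thm}

\begin{proof}
Since $\Jac(X_2)=\mathrm{Res}_{K/F}\Jac(X_2^\circ)$, there is a homomorphism $\phi:\Jac(X_2)\to J_{a,b}$ over $F$ whose restriction to the factor $\Jac(X_2^\circ)$ over $K$ is induced by $\pr$. Fix $\iota:K\to\C$ and take $\chi=\iota\nu_\delta^{a+b}$.

By Proposition \ref{infinite order}, $Y$ is a nonzero element of the $K$-vector space $J_{a,b}(H)\otimes\Q$. Its projection $Y_\iota$ to the eigenspace of $J_{a,b}(H)\otimes\C$ on which $\co_K$ acts through $\iota$ is therefore nonzero. The sum (\ref{heegner}) is equal to $\sum_{\sigma\in\langle\sigma_1\rangle}\chi(\sigma)\sigma Y$, and by (\ref{twist}) its projection to the same eigenspace is $\ell Y_\iota$. So $L(s,\pi^\iota,\chi)$ has a simple zero at $s=1$.

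By (\ref{factor}), one of $L(s,J^\delta_{a,b})$ and $L(s,J^{1/\delta}_{a,b})$ has a simple zero and the other does not vanish. Now apply Proposition \ref{kolyvagin} to both. The point $Y$ shows that $J^\delta_{a,b}(K)$ is infinite, so the zero belongs to $J^\delta_{a,b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $e(\delta)=\pm1$ then $e(\delta^{-2})=\mp2$, and the claim follows from (\ref{iso1}) and Theorem \ref{main} with $(a,b)=(1,-2)$. Suppose $\ell=5$ and let $m$ be as in Proposition \ref{rank zero}. By the case just proved neither $e(p^m)$ nor $e(p^{-m})$ is equal to $1$. These two classes are therefore $2$ and $-2$. As $J^\delta$ depends only on $p$ and $e(\delta)$, the remaining claim follows from Proposition \ref{kolyvagin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $\ell=5$ then by (\ref{iso2}) the Jacobian of $x^5+y^5=\delta$ is isogenous to $J^\delta\times J^{\delta^2}\times J^{\delta^2}$. The residues $\delta^4\equiv6,11,16,21$ correspond to $e(\delta)=1,2,3,4$, and $e(\delta^2)=2e(\delta)$. The first claim now follows from Theorem \ref{thmA}.

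If $\ell=7$ then the curve $y^7=x(\delta-x)^2$ is $C^\delta_{1,2}$. By (\ref{iso3}), for fixed $p$ it depends only on the class of $e(\delta)$ modulo squares. The class $-2$ is a nonsquare in $\F_7$ and $2$ is a square, so the second claim is Theorem \ref{main} with $(a,b)=(1,2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT}
A.~Burungale and Y.~Tian.
\newblock A proof of Sylvester's conjecture.
\newblock Preprint, arXiv:2609.14893.

\bibitem{DV}
S.~Dasgupta and J.~Voight.
\newblock Sylvester's problem and mock Heegner points.
\newblock {\em Proc. Amer. Math. Soc.}, 146:3257--3273, 2018.

\bibitem{DT}
A.~Diaconu and Y.~Tian.
\newblock Twisted Fermat curves over totally real fields.
\newblock {\em Ann. of Math. (2)}, 162:1353--1376, 2005.

\bibitem{FW}
Y.~Fan and X.~Wan.
\newblock $p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem.
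\newblock Preprint, arXiv:2304.09806.

\bibitem{FH}
S.~Friedberg and J.~Hoffstein.
\newblock Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$.
\newblock {\em Ann. of Math. (2)}, 142:385--423, 1995.

\bibitem{gross}
B.~Gross.
\newblock Heegner points on $X_0(N)$.
\newblock In {\em Modular forms (Durham, 1983)}, pages 87--105. Horwood, Chichester, 1984.

\bibitem{GR}
B.~Gross and D.~Rohrlich.
\newblock Some results on the Mordell--Weil group of the Jacobian of the Fermat curve.
\newblock {\em Invent. Math.}, 44:201--224, 1978.

\bibitem{hasse}
H.~Hasse.
\newblock Zetafunktion und $L$-Funktionen zu einem arithmetischen Funktionenk\"orper vom Fermatschen Typus.
\newblock {\em Abh. Deutsch. Akad. Wiss. Berlin Kl. Math. Nat.}, 1954, no.~4.

\bibitem{JPY}
K.~Jeong, J.~Park, and D.~Yhee.
\newblock On the Jacobian of a family of hyperelliptic curves.
\newblock {\em Osaka J. Math.}, 60:43--60, 2023.

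\bibitem{knightly-li}
A.~Knightly and C.~Li.
\newblock Simple supercuspidal representations of $\mathrm{GL}(n)$.
\newblock {\em Taiwanese J. Math.}, 19:995--1029, 2015.

\bibitem{KL}
V.~Kolyvagin and D.~Logachev.
\newblock Finiteness of Sha over totally real fields.
\newblock {\em Math. USSR-Izv.}, 39:829--853, 1992.

\bibitem{kriz}
D.~Kriz.
\newblock Supersingular main conjectures, Sylvester's conjecture and Goldfeld's conjecture.
\newblock Preprint, arXiv:2002.04767.

\bibitem{mazur}
B.~Mazur.
\newblock On the arithmetic of special values of $L$ functions.
\newblock {\em Invent. Math.}, 55:207--240, 1979.

\bibitem{milne}
J.~Milne.
\newblock Introduction to Shimura varieties.
\newblock In {\em Harmonic analysis, the trace formula, and Shimura varieties}, Clay Math. Proc.~4, pages 265--378. Amer. Math. Soc., 2005.

\bibitem{nekovar}
J.~Nekov\'a\v r.
\newblock The Euler system method for CM points on Shimura curves.
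\newblock In {\em $L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser.~320, pages 471--547. Cambridge Univ. Press, 2007.

\bibitem{openai}
OpenAI.
\newblock The Selmer converse for elliptic curves at every prime.
\newblock Preprint, 2026, at \texttt{github.com/openai/math}.

\bibitem{satge}
P.~Satg\'e.
\newblock Un analogue du calcul de Heegner.
\newblock {\em Invent. Math.}, 87:425--439, 1987.

\bibitem{serre}
J.-P. Serre.
\newblock {\em Algebraic groups and class fields}.
\newblock Graduate Texts in Math.~117. Springer, 1988.

\bibitem{stoll1}
M.~Stoll.
\newblock On the arithmetic of the curves $y^2=x^\ell+A$ and their Jacobians.
\newblock {\em J. Reine Angew. Math.}, 501:171--189, 1998.

\bibitem{stoll2}
M.~Stoll.
\newblock On the arithmetic of the curves $y^2=x^\ell+A$, II.
\newblock {\em J. Number Theory}, 93:183--206, 2002.

\bibitem{SY}
M.~Stoll and T.~Yang.
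\newblock On the $L$-function of the curves $y^2=x^5+A$.
\newblock {\em J. London Math. Soc. (2)}, 68:273--287, 2003.

\bibitem{takeuchi}
K.~Takeuchi.
\newblock Arithmetic triangle groups.
\newblock {\em J. Math. Soc. Japan}, 29:91--106, 1977.

\bibitem{vatsal}
V.~Vatsal.
\newblock Multiplicative subgroups of $J_0(N)$ and applications to elliptic curves.
\newblock {\em J. Inst. Math. Jussieu}, 4:281--316, 2005.

\bibitem{voight}
J.~Voight.
\newblock {\em Quaternion algebras}.
\newblock Graduate Texts in Math.~288. Springer, 2021.

\bibitem{waldspurger}
J.-L. Waldspurger.
\newblock Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie.
\newblock {\em Compositio Math.}, 54:173--242, 1985.

\bibitem{weil}
A.~Weil.
\newblock Jacobi sums as ``Gr\"ossencharaktere''.
\newblock {\em Trans. Amer. Math. Soc.}, 73:487--495, 1952.

\bibitem{YZZ}
X.~Yuan, S.-W. Zhang, and W.~Zhang.
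\newblock {\em The Gross--Zagier formula on Shimura curves}.
\newblock Ann. of Math. Studies~184. Princeton Univ. Press, 2013.

\bibitem{zhang}
S.-W. Zhang.
\newblock Heights of Heegner points on Shimura curves.
\newblock {\em Ann. of Math. (2)}, 153:27--147, 2001.

\end{thebibliography}

\end{document}
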